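\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{a4wide,amssymb,bbm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\IND}{\mathbbm 1}
\newcommand{\De}{\mathrm d}
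\newcommand{\pe}{\partial_{\mathrm e}}

\begin{document}

\title[The Wulff construction for Gaussian level-sets]{The Wulff construction for level-set percolation of Gaussian fields with decay exponent $\alpha>d-1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study level-sets of positively correlated Gaussian fields on $\bbZ^d$, $d\geq 2$, whose correlations decay with an exponent $\alpha>d-1$, and so need not be summable. In the strongly percolative regime we construct a surface tension and show that it is a norm. We prove that the cluster of the origin is finite with at least $n$ sites with probability $\exp(-(w+o(1))n^{(d-1)/d})$, where $w$ is the Wulff constant, and that such a cluster has the shape of the Wulff crystal. We also show that the cost of disconnecting a macroscopic body is given by an anisotropic minimal surface. In this regime, this confirms a conjecture of Severo and answers a question of Chiarini, Muirhead and Nitzschner. The range of $\alpha$ is optimal. The main tool is a multiscale contour estimate, which replaces the possibly crumpled boundary of a finite cluster by an almost closed contour whose area is of surface order.
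\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns large deviations in supercritical level-set percolation of Gaussian fields with algebraically decaying correlations. In supercritical Bernoulli percolation, a finite cluster of volume $N^d$ has an exponential cost of order $N^{d-1}$~\cite{KZ}. The constant is determined by a surface tension, and the cluster takes the shape of the Wulff crystal~\cite{ACC,Cerf00,Cerf06}. Strong correlations can destroy this picture, since it may be cheaper to push the field down in a whole region than to build an interface. Our main result is that the Wulff picture holds in the strongly percolative regime as soon as the decay exponent $\alpha$ of the correlations exceeds $d-1$.

For the Gaussian free field, where $\alpha=d-2$, disconnection has a cost of order $N^{d-2}$ and is governed by capacity~\cite{Szn15,Nit18}. Chiarini and Nitzschner~\cite{CN} proved that the level-sets of the membrane model, where $\alpha=d-4$, have a phase transition and a strongly percolative regime. They pointed out that their method also applies to fractional fields, whose exponents fill the interval $(d-2,d)$, and they raised the question of disconnection for the membrane model. Together with Muirhead~\cite{CMN} they have since studied the range $\alpha\leq d-1$. At strongly supercritical levels the cost is of order $N^\alpha$ when $\alpha<d-1$, and it is at most of order $N^{d-1}/\log N$ when $\alpha=d-1$. For $\alpha>d-1$, Severo~\cite{Sev} conjectured a cost of surface order, and proved this for a class of smooth fields with $\alpha>d$. Whether the constant is given by the Wulff construction throughout the range $\alpha>d-1$ is asked in~\cite[Remarks 1.3(5)]{CMN}. We know of no earlier Wulff construction for the level-sets of a correlated Gaussian field. \medskip

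Let us specify the model. Fix $d\geq2$ and a countable set $J$. Under $\bbP$, let $(\xi_{y,j})_{y\in\bbZ^d,j\in J}$ be independent standard Gaussian variables, and for $q\in\ell^2(\bbZ^d\times J)$ set
\begin{equation}\label{eq:field}
\varphi_x=\sum_{y\in\bbZ^d,\,j\in J}q(x-y,j)\,\xi_{y,j},\qquad x\in\bbZ^d.
\end{equation}
We assume that
\begin{align}
& q\geq 0, \tag{A1}\label{A1}\\
& \sum_{|x|_\infty>r,\,j\in J}q(x,j)^2\leq Cr^{-\alpha}\quad\text{for some $\alpha>d-1$ and all $r\geq1$},\tag{A2}\label{A2}\\
& \mathrm{Var}\big[\varphi_0\,\big|\,\varphi_x,\ x\neq0\big]>0.\tag{A3}\label{A3}
\end{align}
No lattice symmetry is required. The main example is the fractional field with covariance $(-\Delta)^{-s}$, $0<s<\frac12$. There $J$ is a point and $q$ is the kernel of $(-\Delta)^{-s/2}$, which is non-negative and $O(|x|^{s-d})$. Thus $\alpha=d-2s$, and the correlations are not summable. Other examples are the massive free field, and the membrane model in dimension at least $d+4$ restricted to $\bbZ^d\times\{0\}$.

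For $h\in\bbR$, call an edge \emph{open} if both its endpoints lie in $E^{\geq h}=\{x:\varphi_x\geq h\}$, and \emph{closed} otherwise. Clusters are the connected components of the graph of open edges. We write $\cC_0$ for the cluster of the origin and $\theta=\theta(h)$ for the probability that it is infinite. Our results hold for $h<\overline h$, the strongly percolative regime of~\cite{DRS,CN}, whose definition is recalled in Section~\ref{sec:notation}. This regime is not empty, see Remark~\ref{rem:contour}.

In~\eqref{eq:tau} we define a surface tension $\tau(\nu)$, the cost per unit area of a closed interface with normal $\nu$. We show in Theorem~\ref{thm:tau} that
\begin{equation}
\text{for $h<\overline h$, the surface tension $\tau$ extends to a norm on $\bbR^d$.}
\end{equation}
The surface energy of a set $E\subseteq\bbR^d$ of finite perimeter, and the Wulff crystal, are
\begin{equation}\label{eq:energy}
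I(E)=\int_{\partial^*E}\tau(\nu_E)\,\De\cH^{d-1},\qquad W=\{x\in\bbR^d:\ x\cdot\nu\leq\tau(\nu)\text{ for all }\nu\in S^{d-1}\}.
\end{equation}
Our main result, Theorem~\ref{thm:wulff}, states that
\begin{equation}\label{eq:introWulff}
\lim_{n\to\infty}n^{-\frac{d-1}{d}}\log\bbP\big[n\leq|\cC_0|<\infty\big]=-d\,|W|^{\frac1d}\,\theta^{-\frac{d-1}{d}},
\end{equation}
and that, conditionally on this event, the rescaled cluster fills a translate of a dilate of $W$ with density $\theta$. In Theorem~\ref{thm:disc} we prove that for a convex or smooth body $D$,
\begin{equation}\label{eq:introDisc}
\lim_{N\to\infty}N^{1-d}\log\bbP\big[ND\text{ is not connected to infinity}\big]=-\inf\{I(E):\ E\supseteq D,\ |E|<\infty\}.
\end{equation}
By the results of~\cite{CMN} quoted above, a positive cost of surface order cannot hold for fields with correlations $K(x)\sim|x|^{-\alpha}$, $\alpha\leq d-1$, in the class considered there.

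The condition $\alpha>d-1$ has a simple explanation. A shift of the field on a box of side $N$ costs $N^\alpha$, so macroscopic boxes decouple at surface order. This is not enough for a proof. The classical argument needs the boundary of the cluster to have area $O(N^{d-1})$, and obtains this from a Peierls bound on connected sets of bad blocks. When $\alpha<d$ there is no such bound. A whole ball of radius $r$ can be made subcritical at cost $r^\alpha$, so a budget of order $N^{d-1}$ buys a bad region of volume $N^{(d-1)d/\alpha}\gg N^{d-1}$, inside which the boundary may be crumpled.

We cover the bad region by dyadic blocks of all sizes, and run the Peierls argument on these blocks. A block of side $r$ has energy almost $r^\alpha$ and entropy only of order $r^{d-1}$. We then route the contour around the large blocks. The new contour has area of surface order, and so few open edges that they can be closed at an arbitrarily small cost per unit area. This is Theorem~\ref{thm:contour}, together with Proposition~\ref{prop:upper}.

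The passage from contours to the variational problem follows the scheme of Cerf~\cite{Cerf00,Cerf06}, see also Bodineau~\cite{Bod}. In particular, the interface lemma and the use of Vitali coverings in Section~\ref{sec:tension} are adapted from~\cite{Cerf00,Cerf06}. For independent models, a control on the size of cutsets goes back to Kesten and Zhang~\cite{KZ} and Zhang~\cite{Zhang}. A multiscale coarse-graining of finite clusters of the free field, formulated in terms of capacity, appears in the work of Panagiotis and Severo~\cite{PS}.

We do not prove that $\overline h$ equals the critical level $h_*$. This equality is known for the free field~\cite{DGRS} and is expected here; for subcritical sharpness see~\cite{Mui}. With it, \eqref{eq:introWulff} and~\eqref{eq:introDisc} would hold at every supercritical level. Our methods also say nothing about the critical level itself. \medskip

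Section~\ref{sec:notation} collects preliminaries, one of which is proved in Appendix~\ref{sec:app}. The contour estimate is the subject of Section~\ref{sec:contour}, and the surface tension that of Section~\ref{sec:tension}. We prove~\eqref{eq:introWulff} and the shape theorem in Section~\ref{sec:wulff}, and~\eqref{eq:introDisc} in Section~\ref{sec:disc}.

Constants $c,C$ are positive and finite, and may vary between occurrences. They may depend on $d$, $q$ and $h$, and within a proof on parameters that have been fixed. Numbered constants keep their value.

\section{Notation and useful results}\label{sec:notation}

Since~\eqref{A2} remains true when $\alpha$ is decreased, we assume from now on that $d-1<\alpha<d$.

We write $B(x,r)$ for the closed $\ell^\infty$-ball in $\bbZ^d$ and $d_\infty$ for the $\ell^\infty$-distance. Sites at $\ell^\infty$-distance one are $*$-neighbors. The symbol $|\cdot|$ denotes cardinality for subsets of $\bbZ^d$ and Lebesgue measure for subsets of $\bbR^d$. For $U\subseteq\bbZ^d$, let $\pe U$ be the set of edges between $U$ and $U^c$. Their endpoints in $U$ form the \emph{inner boundary} of $U$. If $U$ is finite, then $|U|\leq|\pe U|^{d/(d-1)}$, and every non-empty connected subset of $U$ has $\ell^\infty$-diameter less than $|\pe U|$. The following fact is well known, and the proof is that of~\cite{Timar}.

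\begin{lemma}\label{lem:top}
If $U$ and $U^c$ are non-empty and connected, then the inner boundary of $U$ is $*$-connected, and so is the set of all endpoints of edges of $\pe U$.
\end{lemma}

\begin{proof}
Link two edges of $\pe U$ when they lie on a common unit square, and let $\Sigma$ be a connected class for this relation. Every unit square contains an even number of edges of $\Sigma$. As unit squares generate the cycle space, $\Sigma=\pe V$ for some $V$. The function $\IND_V$ is constant on $U$ and on $U^c$, so $\Sigma=\pe U$.
\end{proof}

Let $E_r$ be the set of sites whose cluster has $\ell^1$-diameter at least $r$. Following~\cite{DRS,CN}, the field \emph{strongly percolates} at level $h$ if, for some $\Delta>0$ and all large $L$, the following holds with probability at least $1-\exp(-(\log L)^{1+\Delta})$: the set $E_L$ meets $B(0,L)$, and any two sites of $E_{L/10}\cap B(0,L)$ are joined by an open path in $B(0,2L)$. The level $\overline h$ is the supremum of those $h$ such that the field strongly percolates at all levels below $h$.

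\emph{We fix $h<\overline h$ for the rest of the article.} Unless another level is named, all notions refer to the level $h$. By the Borel--Cantelli lemma there is almost surely a unique infinite cluster $\cC_\infty$, see~\cite[(2.8)]{DRS}. Moreover,
\begin{equation}\label{eq:rightcont}
\lim_{h'\downarrow h}\theta(h')=\theta(h)>0.
\end{equation}
Indeed, as in~\cite{BK}, if $0\in\cC_\infty$ then a finite open path joins $0$ to the infinite cluster at level $h''$, for any fixed $h''\in(h,\overline h)$, and almost surely $\varphi>h$ along this path.

Call a site $x$ \emph{$L$-good} if $E_{L/10}$ meets $B(x,L/2)$, and any two sites of $E_{L/10}\cap B(x,L)$ are joined by an open path in $B(x,2L)$. Otherwise call it \emph{$L$-bad}. For $L\geq10$ this depends only on $E^{\geq h}\cap B(x,2L)$, and
\begin{equation}\label{eq:bad}
\bbP[0\text{ is $L$-bad}]\text{ tends to zero faster than any power of $L$}.
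\end{equation}

We use~\eqref{A1} only through the FKG inequality~\cite{Pitt}. Let $A$ be a decreasing local event for the level-set at a level in $[h-1,h]$, and let $F\subseteq\bbZ^d$ be finite. Let $A^F$ be the event that $A$ occurs once $F$ is removed from the level-set. Then $A^F$ is decreasing, and the FKG inequality gives
\begin{equation}\label{eq:closing}
\bbP[A^F]\leq e^{C|F|}\,\bbP[A].
\end{equation}
From~\eqref{A3} and successive conditioning we get
\begin{equation}\label{eq:nearlevel}
\bbP\big[|\varphi_x-h|\leq\varepsilon\text{ for all }x\in F\big]\leq(C\varepsilon)^{|F|},\qquad\varepsilon>0.
\end{equation}
Let $\varphi^r$ be the field obtained by restricting the sum~\eqref{eq:field} to $|x-y|_\infty\leq r$. By~\eqref{A2}, both $\varphi_x-\varphi^r_x$ and $\varphi^{2r}_x-\varphi^r_x$ have variance at most $Cr^{-\alpha}$.

The macroscopic scale $N\geq3$ is a real parameter. A quantity is \emph{negligible} if it is $O(e^{-AN^{d-1}})$ for every $A$. We set
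\begin{equation}
h_N=h-\frac1{\log N},\qquad \ell_N=\Big\lceil\frac N{(\log N)^2}\Big\rceil,\qquad [U]_N=\frac1N\big(U+[0,1)^d\big)\subseteq\bbR^d.
\end{equation}
The next lemma is a form of the decoupling by truncation described in~\cite[Remark 3.4]{CN}.

\begin{lemma}\label{lem:decoup}
Fix $m\geq1$ and $a>0$. Let $K_1,\dots,K_m\subseteq\bbZ^d$ have at most $N^{d+1}$ sites each and mutual $\ell^\infty$-distances at least $aN$. Then $\varphi$ can be coupled with mutually independent copies $\varphi^{(1)},\dots,\varphi^{(m)}$ of itself so that, outside an event of negligible probability, $|\varphi-\varphi^{(i)}|\leq1/\log N$ on $K_i$ for all $i$.
\end{lemma}

\begin{proof}
Build $\varphi^{(i)}$ from the variables $\xi_{y,j}$ with $d_\infty(y,K_i)\leq aN/3$, and from fresh variables elsewhere. On $K_i$ the difference $\varphi-\varphi^{(i)}$ has variance at most $CN^{-\alpha}$. The exceptional event thus has probability at most $CN^{d+1}\exp(-cN^\alpha/(\log N)^2)$.
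\end{proof}

Partition $\bbZ^d$ into boxes of side $\ell_N$, which we call \emph{tiles}. The $\ell^1$-Poincar\'e inequality in a box gives
\begin{equation}\label{eq:poincare}
\sum_{B\text{ tile}}\min\big(|B\cap U|,|B\setminus U|\big)\leq C\ell_N|\pe U|.
\end{equation}

\begin{lemma}\label{lem:density}
There exists $\delta_N\to0$ such that the event
\[
\cR_N=\big\{|E_{\ell_N}\cap B|\leq(\theta+\delta_N)|B|\text{ for every tile $B$ meeting }B(0,N^d)\big\}
\]
fails with negligible probability.
\end{lemma}

\begin{proof}
It suffices to prove this with a fixed $\delta>0$ in place of $\delta_N$. Write $\ell=\ell_N$. Choose an integer $K$ with $\bbP[0\in E_K]<\theta+\delta/2$. Let $T_x$ be the maximum of $\min_S\varphi$ over the connected sets $S\subseteq B(x,K)$ that contain $x$ and have $\ell^1$-diameter at least $K$. Then $x\in E_K$ if and only if $T_x\geq h$. Pick a bounded Lipschitz function $\chi\geq\IND_{[h,\infty)}$ with $\bbE[\chi(T_0)]\leq\theta+\delta/2$. For large $N$, the sum $Z=\sum_{x\in B}\chi(T_x)$ dominates $|E_\ell\cap B|$. It is a function of the field in a box of side $3\ell$, with Euclidean Lipschitz constant at most $C\ell^{d/2}$.

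In the decomposition $\varphi=\varphi^1+\sum_{j\geq1}(\varphi^{2^j}-\varphi^{2^{j-1}})$, the $j$-th term has variance at most $C2^{-j\alpha}$ and range of dependence $2^{j+1}$. Hence, for a unit vector $(a_x)$ supported in a box of side $3\ell$,
\[
\Big\|\sum_xa_x\varphi_x\Big\|_{L^2(\bbP)}\leq C\sum_{j\geq0}2^{-j\alpha/2}(2^j\wedge\ell)^{d/2}\leq C\ell^{(d-\alpha)/2}.
\]
Gaussian concentration gives $\bbP[Z>(\theta+\delta)\ell^d]\leq e^{-c\ell^\alpha}$. Since $\alpha>d-1$, a union bound over the tiles finishes the proof.
\end{proof}

For sets of finite perimeter we refer to~\cite{Maggi}. We write $\partial^*E$ for the reduced boundary and $\nu_E$ for the outer normal. A \emph{polyhedral set} is a finite union of compact convex polytopes with non-empty interior.

A cluster might consist of several macroscopic pieces that are far apart, and we describe this in the usual concentration-compactness manner. Let $U_N\subseteq\bbZ^d$ be finite sets, indexed by a sequence $N\to\infty$. A finite or countable family $(F_j)$ of sets of finite perimeter is a \emph{profile} of $(U_N)$ if there are $z_N^j\in\bbZ^d$ such that
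\begin{equation}\label{eq:profile}
|z^i_N-z^j_N|_\infty\to\infty\ \text{ for }i\neq j,\qquad [U_N]_N-z_N^j\to F_j\ \text{ in }L^1_{\mathrm{loc}},\qquad |[U_N]_N|\to\sum_j|F_j|<\infty.
\end{equation}

\begin{lemma}\label{lem:profile}
If $|\pe U_N|=O(N^{d-1})$, then a subsequence of $(U_N)$ has a profile.
\end{lemma}

The proof is standard, and is given in Appendix~\ref{sec:app}.

\section{Contour estimate}\label{sec:contour}

In this section we surround the holes of the infinite cluster by contours of controlled area. The holes are defined in terms of an integer $L\geq10$, which is fixed in Lemma~\ref{lem:marked} below. ``Good'' and ``bad'' refer to this $L$.

Let $H$ be the set obtained from $\bbZ^d$ by removing $\cC_\infty$ and all clusters of $\ell^1$-diameter less than $L/10$ that come within $\ell^\infty$-distance $L/2$ of $\cC_\infty$. Here a site outside $E^{\geq h}$ is a cluster by itself. Let $H_0$ be the connected component of the origin in $H$, with $H_0=\varnothing$ if $0\notin H$. Since $H$ is a union of clusters, all edges of $\pe H$ are closed. Also,
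\begin{equation}\label{eq:Hcontains}
\begin{minipage}{0.82\linewidth}
$H$ contains every finite cluster of $\ell^1$-diameter at least $L/10$, and every site $x$ with $B(x,L)\cap\cC_\infty=\varnothing$.
\end{minipage}
\end{equation}

Fix $\beta\in(d-1,\alpha)$ and put $\kappa=\beta-(d-1)\in(0,1)$.

\begin{theorem}\label{thm:contour}
There exist $L$ and $c_1$ such that, for every $t\geq1$, the following holds with probability at least $1-Ce^{-t}$. If $H_0\neq\varnothing$, then for every $\lambda\geq1$ there is a finite set $U\supseteq H_0$, with $U$ and $U^c$ connected, such that
\begin{equation}\label{eq:contour}
|\pe U|\leq c_1\lambda t,\qquad\text{and at most $c_1\lambda^{-\kappa}t$ edges of $\pe U$ are open.}
\end{equation}
\end{theorem}

Taking $\lambda=1$ and using the isoperimetric inequality, we obtain the following bound. In view of~\eqref{eq:Hcontains}, it already shows that finite clusters and disconnection have a cost of surface order.

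\begin{corollary}\label{cor:surface}
For all $n\geq1$, one has $\bbP[|H_0|\geq n]\leq C\exp(-cn^{(d-1)/d})$.
\end{corollary}

We prepare the proof of Theorem~\ref{thm:contour} with three lemmas.

\begin{lemma}\label{lem:boundarybad}
Every site of the inner boundary of $H$ is bad.
\end{lemma}

\begin{proof}
Let $x$ have a neighbor outside $H$. Then $d_\infty(x,\cC_\infty)\leq1+L/10+L/2\leq L$. If $x$ is good, it follows that $E_{L/10}\cap B(x,L)\subseteq\cC_\infty$, and hence that $d_\infty(x,\cC_\infty)\leq L/2$. If $x\in E_{L/10}$, then $x\in\cC_\infty$. If not, the cluster of $x$ is one of the small clusters that were removed. In both cases $x\notin H$.
\end{proof}

Set $R=L^{2d+3}$ and $\varepsilon=L^{-d-1}$. Since $\alpha>1$, we have $\varepsilon^2R^\alpha\geq L$. A \emph{block of generation} $j\geq0$ is a set $B=2^jR\,(z+[0,1)^d)\cap\bbZ^d$ with $z\in\bbZ^d$. We write $j(B)=j$ and $B^+=\{x:d_\infty(x,B)\leq2R\}$. Two blocks are either nested or disjoint. We \emph{mark} blocks by the following rules.
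\begin{itemize}
\item A block $B$ of generation $0$ is marked if there are a function $f:\bbZ^d\to[-\varepsilon,\varepsilon]$ and a $*$-path from $B$, stopped on first reaching $\ell^\infty$-distance $R$ from $B$, all of whose sites are bad for the field $\varphi^R+f$.
\item A block $B$ of generation $j\geq1$ is marked if $\max_{B^+}|\varphi^{2^jR}-\varphi^{2^{j-1}R}|>\varepsilon/(2j^2)$.
\end{itemize}
The function $f$ is there because being bad is not a monotone property. We claim that almost surely
\begin{equation}\label{eq:cover}
\begin{minipage}{0.82\linewidth}
every $*$-connected set $\Gamma$ of bad sites with $\ell^\infty$-diameter at least $3R$ is covered by marked blocks.
\end{minipage}
\end{equation}
Indeed, let $x\in\Gamma$, and let $B$ be the block of generation $0$ containing $x$. If no larger block containing $x$ is marked, then $|\varphi-\varphi^R|\leq\sum_j\varepsilon/(2j^2)\leq\varepsilon$ on $B^+$. The set $\Gamma$ contains a $*$-path from $x$ to distance $R$ from $B$. As $2L\leq R$, the choice $f=(\varphi-\varphi^R)\IND_{B^+}$ shows that $B$ is marked.

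A \emph{chain} is a finite non-empty family $\cQ$ of disjoint blocks whose union is $*$-connected and has the origin in its convex hull. For any finite family of blocks, define its weight
\[
T(\cQ)=\sum_{B\in\cQ}2^{\beta j(B)}.
\]

\begin{lemma}\label{lem:entropy}
There is $c_2$, depending only on $d$, such that for every integer $n\geq1$ at most $e^{c_2n}$ chains have weight at most $n$.
\end{lemma}

\begin{proof}
Call the blocks of generation $0$ cells. The shell of a block $B$ consists of the cells of $B$ that have a face on the boundary of $B$. It is connected, and has at most $2d\,2^{(d-1)j(B)}$ cells. Since $\beta\geq d-1$, the shells of a chain of weight at most $n$ form a $*$-connected set of at most $2dn$ cells. This set has the origin in its convex hull, so by the usual bound on lattice animals there are at most $C(d)^n$ choices for it.

For each of its cells, record which of the $2d$ faces lie on the boundary of the block of the chain containing that cell. This costs a factor at most $2^{4d^2n}$, and it determines the chain. Indeed, the lowest corner cells of the blocks are those with all $d$ lower faces recorded. The side of a block is found by moving from this cell in the first coordinate direction until the upper face in that direction is recorded.
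\end{proof}

\begin{lemma}\label{lem:marked}
If $L$ is large enough, then for every finite family $\cQ$ of distinct blocks,
\begin{equation}\label{eq:allmarked}
\bbP[\text{all blocks of $\cQ$ are marked}]\leq e^{-(c_2+1)T(\cQ)}.
\end{equation}
\end{lemma}

\begin{proof}
In this proof, constants do not depend on $L$. Let $p_j$ be the probability that a block of generation $j$ is marked. The Gaussian tail bound gives
\begin{equation}\label{eq:pj}
p_j\leq2(5\cdot2^jR)^d\exp\big(-cLj^{-4}2^{\alpha j}\big),\qquad j\geq1.
\end{equation}

We next show that $p_0\to0$ as $L\to\infty$. Let $B$ have generation $0$. By~\eqref{eq:bad} and the Gaussian tail bound, with probability tending to one no site of $B^+$ is bad for $\varphi$, and $|\varphi-\varphi^R|\leq\varepsilon$ on $B^+$. Suppose that this holds and that $B$ is marked. For each site $x$ of the path, the level-sets of $\varphi$ and $\varphi^R+f$ differ in $B(x,2L)$. So this ball contains a site $y$ with $|\varphi_y-h|\leq2\varepsilon$.

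Let $x_1$ be the start of the path, and let $x_{i+1}$ be the site that follows its last visit to $B(x_i,5L-1)$. Since $R\geq5L^2$, this defines at least $L$ sites. Their mutual distances are at least $5L$, and consecutive ones are at distance exactly $5L$. The corresponding sites $y_1,\dots,y_L$ are distinct and satisfy $|y_{i+1}-y_i|_\infty\leq9L$. By~\eqref{eq:nearlevel}, such a sequence exists with probability at most
\[
(5R)^d(19L)^{dL}(C\varepsilon)^L\leq(5R)^d(C/L)^L,
\]
which tends to zero.

Put $w_j=8^{-d}(j+2)^{-2}$. As $\beta<\alpha$, it follows from~\eqref{eq:pj} and $p_0\to0$ that for large $L$,
\[
p_j^{w_j}\leq\exp\big(-(c_2+1)2^{\beta j}\big)\qquad\text{for all }j\geq0.
\]
The marking of a block of generation $j$ depends only on the variables $\xi_{y,\cdot}$ with $y$ within distance $3\cdot2^jR$ of it. Split $\cQ$ into classes $\cQ_{j,u}$ according to the generation $j$ and the residue $u$ of the index $z$ modulo $8$. Within one class the markings are independent. Since $\sum_{j,u}w_j\leq1$, the probability in~\eqref{eq:allmarked} is at most
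\[
\min_{j,u}p_j^{|\cQ_{j,u}|}\leq\prod_{j,u}p_j^{w_j|\cQ_{j,u}|}\leq e^{-(c_2+1)T(\cQ)}.\qedhere
\]
\end{proof}

From now on $L$ is fixed as in Lemma~\ref{lem:marked}.

\begin{proof}[Proof of Theorem~\ref{thm:contour}]
By Lemmas~\ref{lem:entropy} and~\ref{lem:marked},
\begin{equation}\label{eq:peierls}
\bbP[\text{some chain of marked blocks has weight larger than $t$}]\leq\sum_{n\geq t}e^{c_2n-(c_2+1)(n-1)}\leq Ce^{-t}.
\end{equation}
By~\eqref{eq:pj}, almost surely each site lies in finitely many marked blocks, so every marked block lies in a maximal one. Let $\Gamma$ be a finite set as in~\eqref{eq:cover} with the origin in its convex hull. The maximal marked blocks meeting $\Gamma$ form a chain that covers $\Gamma$, and its weight is at least $R^{-1}$ times the diameter of $\Gamma$. By~\eqref{eq:peierls} and translation invariance, all $*$-connected sets of bad sites are therefore almost surely finite.

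Assume that the event in~\eqref{eq:peierls} fails and that $H_0\neq\varnothing$. Let $U_0$ be the complement of the connected component of $H_0^c$ that contains $\cC_\infty$. Then $U_0\supseteq H_0$, both $U_0$ and $U_0^c$ are connected, and $\pe U_0\subseteq\pe H$ consists of closed edges. By Lemmas~\ref{lem:top} and~\ref{lem:boundarybad}, the inner boundary $\Gamma$ of $U_0$ is a $*$-connected set of bad sites, so it is finite. As $U_0^c$ is infinite and $d\geq2$, the set $U_0$ is finite. In particular the origin lies in the convex hull of $\Gamma$.

If $\Gamma$ has diameter less than $3R$, we take $U=U_0$. Otherwise let $\cQ$ be the chain of maximal marked blocks meeting $\Gamma$, so that $T(\cQ)\leq t$. Call $B\in\cQ$ large if $2^{j(B)}>\lambda$, and small otherwise. Let $U_1$ be the union of $U_0$ and the large blocks. This set is connected. An edge of $\pe U_1$ is either a boundary edge of a large block, or an edge of $\pe U_0$ whose inner endpoint lies in a small block. Edges of the second kind are closed. The numbers of edges of the two kinds are at most
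\[
\sum_{B\text{ large}}2d\,(2^{j(B)}R)^{d-1}\leq2dR^{d-1}\lambda^{-\kappa}t
\quad\text{and}\quad
\sum_{B\text{ small}}2d\,(2^{j(B)}R)^{d}\leq2dR^{d}\lambda^{1-\kappa}t.
\]
Finally, let $U$ be the complement of the infinite component of $U_1^c$. Then $U$ and $U^c$ are connected and $\pe U\subseteq\pe U_1$, which gives~\eqref{eq:contour}.
\end{proof}

\begin{remark}\label{rem:contour}
1) The condition $\alpha>d-1$ was used twice. It makes the weight of a block dominate its entropy in Lemma~\ref{lem:entropy}. It also gives $\kappa>0$, so that going around a large block is cheap compared with the cost of marking it.

2) The same argument shows that $\overline h>-\infty$. Declare $x$ bad when $\varphi_x<h$, choose $L$ large, and then choose $h$ so negative that $p_0$ is small. Then~\eqref{eq:cover} and~\eqref{eq:peierls} hold, so the diameter of the $*$-cluster of the origin in $\{\varphi<h\}$ has an exponential tail. Strong percolation follows by duality, as in the proof of~\cite[Theorem 5.1]{CN}.
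\end{remark}

\section{The surface tension}\label{sec:tension}

We now define the surface tension, and show that it measures the cost of closed contours of a given macroscopic shape. Distances in this section are Euclidean.

For $\nu\in S^{d-1}$, a \emph{$\nu$-cube} is an open cube $Q\subseteq\bbR^d$ with two faces orthogonal to $\nu$. The hyperplane through its center orthogonal to $\nu$ is its \emph{equator}. The equator bounds two open half-spaces $\Pi_Q^-$ and $\Pi_Q^+$, with $\nu$ pointing into $\Pi_Q^+$. Let $\cD(Q)$ be the event that no open path, each of whose edges has an endpoint in $Q$, joins $\Pi^-_Q\setminus Q$ to $\Pi_Q^+\setminus Q$. Equivalently,
\begin{equation}\label{eq:pinned}
\begin{minipage}{0.82\linewidth}
some $U_Q\subseteq\bbZ^d$ contains all sites of $\Pi_Q^-\setminus Q$ and none of $\Pi_Q^+\setminus Q$, and every edge of $\pe U_Q$ with an endpoint in $Q$ is closed.
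\end{minipage}
\end{equation}
The surface tension is
\begin{equation}\label{eq:tau}
\tau(\nu)=\liminf_{n\to\infty}\ \inf\big\{-n^{1-d}\log\bbP[\cD(Q)]:\ Q\text{ is a $\nu$-cube of side }n\big\},
\end{equation}
where $n$ is real. Clearly $\tau(-\nu)=\tau(\nu)$. Removing the sites near the equator from the level-set and using~\eqref{eq:closing} shows that $\tau\leq C$. For a polyhedral set, the energy $I$ in~\eqref{eq:energy} is a finite sum, so it is defined before any regularity of $\tau$ is known.

\begin{theorem}\label{thm:tau}
The function $\tau$ is the restriction to $S^{d-1}$ of a norm on $\bbR^d$.
\end{theorem}

We deduce this from a lower and an upper bound, which are also used in the later sections. For a polyhedral set $E$, let $\cL_N(E)$ be the event that there is $U\subseteq\bbZ^d$ such that $U$ agrees with $NE$ at all sites at distance more than $\sqrt N$ from $N\partial E$, and all edges of $\pe U$ are closed at level $h_N$.

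\begin{lemma}\label{lem:lower}
For every polyhedral set $E$, one has $\liminf_NN^{1-d}\log\bbP[\cL_N(E)]\geq-I(E)$.
\end{lemma}

\begin{proof}
Fix a small $\delta>0$. For each outer normal $\nu$ of a face of $E$, choose a $\nu$-cube $Q_\nu$ of side $n_\nu\geq1/\delta$ with
\[
\bbP[\cD(Q_\nu)]>\exp\big(-(\tau(\nu)+\delta)n_\nu^{d-1}\big).
\]
As $Q_\nu$ is fixed, the same bound holds at level $h_N$ for large $N$.

On each face of $NE$, with normal $\nu$, draw a square grid of mesh $n_\nu+3\sqrt d$ aligned with $Q_\nu$. Discard the grid points within distance $\sqrt N$ of another face. For each remaining point, take a translate of $Q_\nu$ by a vector of $\bbZ^d$ whose center is within $\sqrt d$ of that point. No edge joins two of these cubes. Let $F$ be the set of sites that lie in none of the cubes and are within $\sqrt d$ of $N\partial E$. Then $|F|\leq C(E)\delta N^{d-1}$ for large $N$.

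Suppose that $\cD(Q)$ occurs at level $h_N$ for each of the cubes, and that $\varphi<h_N$ on $F$. Let $U$ agree with the set $U_Q$ of~\eqref{eq:pinned} in each cube $Q$, and with $NE$ elsewhere. An edge of $\pe U$ that meets no cube has its endpoints in $F$. An edge of $\pe U$ with an endpoint in $Q$ belongs to $\pe U_Q$, unless its other endpoint is outside $Q$ and $U_Q$ disagrees with $NE$ there. Such a site lies between the face and the equator of $Q$, so it is in $F$. Hence $\cL_N(E)$ occurs. By the FKG inequality,
\[
\bbP[\cL_N(E)]\geq\exp\big(-(I(E)+C(E)\delta)N^{d-1}\big)
\]
for large $N$, and we let $\delta\to0$.
\end{proof}

For a $\nu$-cube $Q$ of side $n$ and $\eta>0$, let $\cS(Q,\eta)$ be the event that there is $U\subseteq\bbZ^d$ which disagrees with $\Pi_Q^-$ on at most $\eta n^d$ sites of $Q$, and such that all edges of $\pe U$ with both endpoints in $Q$ are closed. This event is decreasing and depends only on the field in $Q$.

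\begin{lemma}\label{lem:interface}
For every $\delta>0$ there is $\eta>0$ such that, for all large $n$ and all $\nu$-cubes $Q$ of side $n$,
\[
\bbP[\cS(Q,\eta)]\leq e^{\delta n^{d-1}}\,\bbP[\cD(Q)].
\]
\end{lemma}

\begin{proof}
Take $\eta$ small. For $1\leq i\leq\lceil\sqrt\eta\,n\rceil$, let $Q_i$ be the cube of side $n-5i$ obtained by shrinking $Q$ about its center. Let $A_i$ be the set of sites within distance $1$ of $\partial Q_i$, and let $Z_i$ be the set of sites of $Q\setminus Q_i$ within distance $1$ of the equator. The sets $A_i$ are disjoint subsets of $Q$. Moreover $|A_i|\leq Cn^{d-1}$ and $|Z_i|\leq C\sqrt\eta\,n^{d-1}$, with $C$ independent of $\eta$.

Let $U$ realize $\cS(Q,\eta)$. For some $i$, the set $G$ of sites of $A_i$ where $U$ and $\Pi_Q^-$ disagree has at most $\sqrt\eta\,n^{d-1}$ elements. Let $U'$ agree with $U$ in $Q_i$ and with $\Pi_Q^-$ elsewhere. Consider an edge of $\pe U'$ with an endpoint in $Q$. If it has no endpoint in $Q_i$, it has one in $Z_i$. If it has an endpoint in $Q_i$ and none in $G$, it is an edge of $\pe U$ inside $Q$, so it is closed. Thus $\cD(Q)^{G\cup Z_i}$ occurs.

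There are at most $n\,(C/\sqrt\eta)^{\sqrt\eta\,n^{d-1}}$ choices of $(i,G)$. A union bound and~\eqref{eq:closing} give the claim when $\eta$ is small enough.
\end{proof}

\begin{lemma}\label{lem:upper}
Let $(U_N)$ have the profile $(F_j)$, and let $\eta_N\to0$. Let $\cA_N$ be the event that there is $U\subseteq\bbZ^d$ with $|U\triangle U_N|\leq\eta_NN^d$ such that all edges of $\pe U$ are closed at level $h_N$. Then for every Borel function $g$ on $S^{d-1}$ with $0\leq g\leq\tau$,
\[
\limsup_NN^{1-d}\log\bbP[\cA_N]\leq-\sum_j\int_{\partial^*F_j}g(\nu_{F_j})\,\De\cH^{d-1}.
\]
\end{lemma}

\begin{proof}
It suffices to prove the bound with the sum restricted to finitely many $j$. Fix $\delta>0$, and take $\eta$ from Lemma~\ref{lem:interface}. Let $F$ be one of the sets considered. For $x\in\partial^*F$, let $Q$ be a $\nu_F(x)$-cube of side $r$ centered at $x$. By De Giorgi's blow-up theorem and the Lebesgue--Besicovitch differentiation theorem, for $\cH^{d-1}$-almost every $x$ and all small $r$,
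\begin{equation}\label{eq:blowup}
\begin{gathered}
|(F\triangle\Pi_Q^-)\cap Q|\leq\tfrac12\eta r^d,\qquad \cH^{d-1}(\partial^*F\cap\overline Q)\geq\tfrac12r^{d-1},\\
\int_{\partial^*F\cap\overline Q}g(\nu_F)\,\De\cH^{d-1}\leq\big(g(\nu_F(x))+\delta\big)r^{d-1}.
\end{gathered}
\end{equation}
The Vitali covering theorem for Hausdorff measure~\cite[Theorem 1.10]{Fal} gives a sequence of such cubes with disjoint closures, such that either $\sum r^{d-1}=\infty$, or the closures cover almost all of $\partial^*F$. The second inequality in~\eqref{eq:blowup} excludes the first case.

Keeping finitely many cubes for each set, we obtain $\nu_i$-cubes $Q_i$ of sides $r_i$, attached to the sets $F_{j(i)}$, such that
\[
\sum_ir_i^{d-1}\leq C,\qquad\sum_i\tau(\nu_i)r_i^{d-1}\geq\sum_j\int_{\partial^*F_j}g(\nu_{F_j})\,\De\cH^{d-1}-C\delta,
\]
where $C$ does not depend on $\delta$. The cubes $Q_{i,N}=N(Q_i+z_N^{j(i)})$ have mutual distances at least a positive multiple of $N$. By~\eqref{eq:profile} and the first inequality in~\eqref{eq:blowup}, for large $N$ the event $\cA_N$ implies that all the events $\cS(Q_{i,N},\eta)$ occur at level $h_N$.

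Apply Lemma~\ref{lem:decoup} to these cubes. Outside an event of negligible probability, $\cS(Q_{i,N},\eta)$ then occurs at level $h$ for $\varphi^{(i)}$, for every $i$. By Lemma~\ref{lem:interface} and~\eqref{eq:tau}, up to a negligible term,
\[
\bbP[\cA_N]\leq\prod_i\bbP[\cS(Q_{i,N},\eta)]\leq\exp\Big(-N^{d-1}\sum_i(\tau(\nu_i)-2\delta)r_i^{d-1}\Big)
\]
for large $N$. We conclude by letting $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tau}]
We begin with positivity. Let $E$ be a rectangular box centered at the origin, with height $s$ in the direction $\nu$ and all other sides of length one. On $\cL_N(E)$, the set $U$ is finite and its boundary edges are closed, so $U$ does not meet $\cC_\infty$. By~\eqref{eq:Hcontains}, $|H_0|\geq sN^d/2$ for large $N$. Corollary~\ref{cor:surface} and Lemma~\ref{lem:lower} give
\[
cs^{(d-1)/d}\leq I(E)\leq2\tau(\nu)+Cs,
\]
with constants independent of $s$ and $\nu$. A small $s$ shows that $\inf\tau>0$.

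It remains to prove that $\tau(\nu)\leq a_1\tau(\nu_1)+a_2\tau(\nu_2)$ whenever $\nu=a_1\nu_1+a_2\nu_2$, with $a_1,a_2>0$ and unit vectors $\nu,\nu_1,\nu_2$. We may assume that $\nu_1\neq\pm\nu_2$. In the plane spanned by $\nu_1$ and $\nu_2$ there is a triangle with sides $1,a_1,a_2$ and outer normals $-\nu,\nu_1,\nu_2$. Let $E$ be a closed unit $\nu$-cube with two edge directions in this plane. Let $E^k$ be obtained by covering its top face with $k$ adjacent prisms, whose cross-section is this triangle scaled by $1/k$. Then $|E^k\triangle E|=O(1/k)$ and
\[
I(E^k)=I(E)-\tau(\nu)+a_1\tau(\nu_1)+a_2\tau(\nu_2)+O(1/k).
\]
If $k(N)\to\infty$ slowly enough, Lemma~\ref{lem:lower} gives
\[
\liminf_NN^{1-d}\log\bbP[\cL_N(E^{k(N)})]\geq-\lim_kI(E^k).
\]
On the other hand, $\cL_N(E^{k(N)})$ implies the event $\cA_N$ for $U_N=NE\cap\bbZ^d$ and some $\eta_N\to0$. Apply Lemma~\ref{lem:upper} with $g=\tau$ on the normals of $E$ and $g=0$ elsewhere. We get $\lim_kI(E^k)\geq I(E)$, which is the required inequality.
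\end{proof}

In particular $\tau$ is continuous, and Lemma~\ref{lem:upper} applies with $g=\tau$.

\section{Large finite clusters}\label{sec:wulff}

This section contains the proof of the main result. By Theorem~\ref{thm:tau}, the Wulff crystal $W$ is a convex body with support function $\tau$. Let $W_*$ be its dilate of volume $1/\theta$, and set
\begin{equation}
w=I(W_*)=d\,|W|^{\frac1d}\,\theta^{-\frac{d-1}d}\in(0,\infty).
\end{equation}
We use the Wulff inequality in the stable form of Figalli, Maggi and Pratelli~\cite[Theorem 1.1]{FMP}. If $F$ has finite perimeter and $0<|F|<\infty$, and $W_F$ is the dilate of $W$ of volume $|F|$, then
\begin{equation}\label{eq:FMP}
I(F)\geq d\,|W|^{\frac1d}|F|^{\frac{d-1}d}\Big(1+c\,\inf_{z\in\bbR^d}\frac{|F\triangle(W_F+z)|^2}{|F|^2}\Big).
\end{equation}
We describe the cluster by the measure $\mu_N=N^{-d}\sum_{x\in\cC_0}\delta_{x/N}$. For a finite signed measure $\mu$, let $\|\mu\|$ be the supremum of $\int f\,\De\mu$ over the $1$-Lipschitz functions $f:\bbR^d\to[-1,1]$.

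\begin{theorem}\label{thm:wulff}
Assume \eqref{A1}--\eqref{A3} and $h<\overline h$. Then
\begin{equation}\label{eq:volume}
\lim_{N\to\infty}N^{1-d}\log\bbP\big[N^d\leq|\cC_0|<\infty\big]=-w.
\end{equation}
Moreover, for every $\delta>0$,
\begin{equation}\label{eq:shape}
\limsup_{N\to\infty}N^{1-d}\log\bbP\Big[\inf_{z\in\bbR^d}\big\|\mu_N-\theta\IND_{W_*+z}\,\De x\big\|\geq\delta\ \Big|\ N^d\leq|\cC_0|<\infty\Big]<0.
\end{equation}
\end{theorem}

The upper bounds come from the following proposition, in which the contour of Theorem~\ref{thm:contour} is closed and then compared with a deterministic one.

\begin{proposition}\label{prop:upper}
Let $\cF_N$ be deterministic families of finite subsets of $\bbZ^d$. Let $\cE_N$ be events on which $H_0\neq\varnothing$, and on which every finite $U\supseteq H_0$ with $|\pe U|\leq N^{d-1}\log N$ belongs to $\cF_N$. Let $I_*$ be the infimum of $\sum_jI(F_j)$ over all profiles of sequences $U_N\in\cF_N$, taken along any sequence $N\to\infty$. Then
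\[
\limsup_NN^{1-d}\log\bbP[\cE_N]\leq-I_*.
\]
\end{proposition}

\begin{proof}
Fix $A\geq1$ and $\lambda\geq4$. Put $t=AN^{d-1}$, $m=\lceil c_1\lambda t\rceil$ and $k=\lceil c_1\lambda^{-\kappa}t\rceil$. Let $\cF_N'$ consist of the sets $U\in\cF_N$ with $U\subseteq B(0,m)$ and $|\pe U|\leq m$. Let $\cE'_N$ be the event that some $U\in\cF_N'$ has all its boundary edges closed at level $h_N$. This is a decreasing local event.

\emph{Step 1: closing the contour.} Let $\cP$ be the family of sets of at most $2k$ sites that are contained in some $*$-connected subset of $B(0,m)$ with at most $2m$ sites. Such a subset is visited by a $*$-path with at most $4m$ steps. List the points of a non-empty $F\in\cP$ in the order of their first visits. Then $F$ is determined by its first point and by $2k$ increments, some of them zero, of total $\ell^1$-norm at most $4dm$. Hence, for large $N$,
\begin{equation}\label{eq:countP}
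|\cP|\leq1+(2m+1)^d\,2^{2dk}\binom{4dm+2dk}{2dk}\leq e^{c_3k\log\lambda},
\end{equation}
where $c_3$ does not depend on $A$ or $\lambda$. By~\eqref{eq:nearlevel}, the probability that $h_N\leq\varphi<h$ on some $F\in\cP$ with exactly $k$ elements is at most $|\cP|(C/\log N)^k$. This is negligible.

Suppose that there is no such $F$, that $\cE_N$ occurs, and that the conclusion of Theorem~\ref{thm:contour} holds. For large $N$, the set $U$ given by that theorem belongs to $\cF_N'$. By Lemma~\ref{lem:top}, the endpoints of $\pe U$ form a $*$-connected subset of $B(0,m)$ with at most $2m$ sites. So fewer than $k$ of them satisfy $h_N\leq\varphi<h$. Let $F$ consist of these sites, and of one endpoint of each edge of $\pe U$ that is open at level $h$. Then $F\in\cP$, and every edge of $\pe U$ is closed at level $h_N$ or has an endpoint in $F$. Thus $(\cE'_N)^F$ occurs. By a union bound, \eqref{eq:closing} and~\eqref{eq:countP}, for large $N$,
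\begin{equation}\label{eq:step1}
\bbP[\cE_N]\leq Ce^{-AN^{d-1}}+\exp\big(c_4A\lambda^{-\kappa}(\log\lambda)N^{d-1}\big)\,\bbP[\cE_N'],
\end{equation}
where $c_4$ does not depend on $A$ or $\lambda$.

\emph{Step 2: reduction to one shape.} For $U\in\cF_N'$, let $\widehat U$ be the union of the tiles at least half of whose sites are in $U$. By~\eqref{eq:poincare}, $|U\triangle\widehat U|\leq C\ell_Nm=o(N^d)$. Since $|U|\leq m^{d/(d-1)}$, the set $\widehat U$ has $O((\log N)^{2d})$ tiles, and all of them meet $B(0,m)$. So $\widehat U$ takes only $e^{o(N^{d-1})}$ values.

Choose a representative in $\cF_N'$ for each value. By a union bound, whenever $\cF_N'\neq\varnothing$ there is a deterministic $U_N\in\cF_N'$ with
\[
\bbP[\cE_N']\leq e^{o(N^{d-1})}\,\bbP[\cA_N],
\]
where $\cA_N$ is the event of Lemma~\ref{lem:upper} for some $\eta_N\to0$. Along any sequence $N\to\infty$, Lemma~\ref{lem:profile} gives a subsequence on which $(U_N)$ has a profile. Lemma~\ref{lem:upper} therefore yields $\limsup_NN^{1-d}\log\bbP[\cE_N']\leq-I_*$. We insert this in~\eqref{eq:step1}, let $\lambda\to\infty$, and then let $A\to\infty$.
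\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wulff}]
\emph{The lower bound in~\eqref{eq:volume}.} Let $P$ be a convex polytope with the origin in its interior and $\theta|P|>1$. Such polytopes can be chosen with $I(P)$ arbitrarily close to $w$. By~\eqref{eq:rightcont}, there are $h'\in(h,\overline h)$ and $s<s'<1$ with $\theta(h')|sP|>1$. Let $\cJ_N$ be the event that at level $h'$ the origin is joined to at least $N^d$ sites by open paths in $s'NP$.

By~\eqref{eq:bad} at level $h'$ and the ergodic theorem, with probability tending to one all sites of $NP$ are $\lfloor\sqrt N\rfloor$-good at level $h'$, and $sNP$ contains at least $N^d$ sites of the infinite cluster at that level. Chaining the local connections along a segment shows that all these sites are then joined to each other in $s'NP$. Hence $\liminf_N\bbP[\cJ_N]\geq\theta(h')>0$.

The event $\cL_N(P)$ depends only on the field within distance $\sqrt N+1$ of $N\partial P$. Apply Lemma~\ref{lem:decoup} to this region and to $s'NP$. Suppose that the coupling succeeds, that $\cL_N(P)$ occurs for $\varphi^{(1)}$, and that $\cJ_N$ occurs for $\varphi^{(2)}$. For large $N$, the contour is then closed and the paths are open for $\varphi$ at level $h$. So, up to a negligible term,
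\[
\bbP[N^d\leq|\cC_0|<\infty]\geq\bbP[\cL_N(P)]\,\bbP[\cJ_N],
\]
and Lemma~\ref{lem:lower} gives the lower bound.

\emph{The upper bound in~\eqref{eq:volume}.} By Lemma~\ref{lem:density}, we may work on $\cE_N=\cR_N\cap\{N^d\leq|\cC_0|<\infty\}$. For large $N$, on this event $\cC_0\subseteq E_{\ell_N}$, and $\cC_0\subseteq H_0$ by~\eqref{eq:Hcontains}. Let $U\supseteq H_0$ be finite with $|\pe U|\leq N^{d-1}\log N$. Then $\cC_0\subseteq B(0,N^d)$. Thus for every tile $B$, the number $|\cC_0\cap B|$ is at most $|U\cap B|$ and at most $(\theta+\delta_N)|B|$. Consequently
\[
|\cC_0\cap B|\leq(\theta+\delta_N)|U\cap B|+2\min\big(|B\cap U|,|B\setminus U|\big).
\]
By~\eqref{eq:poincare},
\begin{equation}\label{eq:excess}
N^{-d}\sum_B\big(|\cC_0\cap B|-\theta|U\cap B|\big)_+\leq\delta_N|[U]_N|+C/\log N.
\end{equation}
In particular $|[U]_N|\geq v_N$, where $v_N=(1-C/\log N)/(\theta+\delta_N)\to1/\theta$.

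Apply Proposition~\ref{prop:upper} with $\cF_N=\{U\text{ finite}:|[U]_N|\geq v_N\}$. Consider a profile $(F_j)$. Its total volume $V$ is at least $1/\theta$. Label the sets so that $F_1$ has the largest volume. By~\eqref{eq:FMP},
\begin{equation}\label{eq:concave}
\sum_jI(F_j)\geq d|W|^{\frac1d}\sum_j|F_j|^{\frac{d-1}d}\geq d|W|^{\frac1d}\,V|F_1|^{-\frac1d}\geq d|W|^{\frac1d}V^{\frac{d-1}d}\geq w.
\end{equation}
Hence $I_*\geq w$, and~\eqref{eq:volume} is proved.

\emph{Proof of~\eqref{eq:shape}.} On $\cE_N$, let $U$ be as above, and suppose that $|[U]_N\triangle(W_*+z)|\leq\delta/3$ for some $z$. Then $\theta|U|-|\cC_0|\leq\delta N^d/3$. Together with~\eqref{eq:excess}, this gives
\[
N^{-d}\sum_B\big||\cC_0\cap B|-\theta|U\cap B|\big|\leq\delta/3+o(1).
\]
As $\ell_N=o(N)$, we obtain $\|\mu_N-\theta\IND_{W_*+z}\,\De x\|\leq2\delta/3+o(1)$, with a deterministic error term. Therefore Proposition~\ref{prop:upper} applies to the intersection of $\cE_N$ with the event in~\eqref{eq:shape}, with the families
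\[
\cF_N=\big\{U\text{ finite}:\ |[U]_N|\geq v_N,\ \ |[U]_N\triangle(W_*+z)|>\delta/3\text{ for all }z\in\bbR^d\big\}.
\]
In view of~\eqref{eq:volume}, it suffices to show that now $I_*>w$. For a profile of these families, \eqref{eq:profile} gives $|([U_N]_N-z_N^1)\triangle F_1|\to V-|F_1|$, so that
\begin{equation}\label{eq:far}
V-|F_1|+\inf_z|F_1\triangle(W_*+z)|\geq\delta/3.
\end{equation}
Suppose that the energies of a sequence of such profiles tend to $w$. By~\eqref{eq:concave}, both $V$ and $|F_1|$ tend to $1/\theta$. Since $I(F_1)\leq w+o(1)$, inequality~\eqref{eq:FMP} forces the infimum in~\eqref{eq:far} to tend to zero. This contradicts~\eqref{eq:far}.
\end{proof}

\section{Disconnection}\label{sec:disc}

We finally identify the cost of the disconnection events studied in~\cite{CMN}. Let $D$ be the closure of a bounded connected open set containing the origin. Assume that $D$ is convex or has a $C^1$ boundary. Let $O$ be an open set containing the convex hull of $D$. We write $\mathrm{Dis}_N(D,O)$ for the event that all clusters meeting $ND$ are finite and contained in $NO$. The choice $O=\bbR^d$ gives disconnection from infinity.

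\begin{theorem}\label{thm:disc}
Assume \eqref{A1}--\eqref{A3} and $h<\overline h$. Then
\begin{equation}\label{eq:disc}
\lim_{N\to\infty}N^{1-d}\log\bbP[\mathrm{Dis}_N(D,O)]=-\inf\big\{I(E):\ E\supseteq D\text{ has finite perimeter and volume}\big\}.
\end{equation}
The infimum is positive and finite, and equals $I(D)$ when $D$ is convex.
\end{theorem}

\begin{proof}
We first note that intersecting a set $E$ of finite perimeter and volume with a half-space does not increase $I$. Indeed, by the divergence theorem, the area vector of the new flat face equals the integral of $\nu_E$ over the part of $\partial^*E$ that is removed, and $\tau$ is a norm. The same then holds for convex polytopes and, by lower semicontinuity of $I$, for convex bodies. This proves the last assertion. Positivity of the infimum follows from~\eqref{eq:FMP}.

\emph{Upper bound.} Let $S_N$ be the connected component of the origin in $\{x\in\bbZ^d:B(x,L)\subseteq ND\}$. The interior of $D$ is connected and $|\partial D|=0$, so $|D\setminus[S_N]_N|\to0$. On $\mathrm{Dis}_N(D,O)$ we have $H_0\supseteq S_N$, by~\eqref{eq:Hcontains}. Apply Proposition~\ref{prop:upper} with $\cF_N$ the family of finite sets containing $S_N$.

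Consider a profile $(F_j)$ of a sequence $U_N\in\cF_N$. If all the sequences $z_N^j$ diverged, we would have $\lim_N|[U_N]_N|\geq|D|+\sum_j|F_j|$, contrary to~\eqref{eq:profile}. So one of them is constant along a subsequence, and a translate of the corresponding $F_j$ contains $D$ up to a null set. Thus $I_*$ is at least the infimum in~\eqref{eq:disc}.

\emph{Lower bound.} Let $E\supseteq D$ have finite perimeter and volume, and let $\delta>0$. After intersecting with a convex polytope, we may assume that the closure of $E$ is a compact subset of $O$. Choose a smooth compactly supported vector field whose flow $\Phi_s$ maps the interior of $D$ onto a neighborhood of $D$ for small $s>0$. In the $C^1$ case, any field pointing strictly outwards along $\partial D$ will do. In the convex case, take a field equal to $x$ near $D$. As $\tau$ is continuous, $I(\Phi_s(E))\to I(E)$ when $s\to0$. We thus find a set $E'$, relatively compact in $O$, which contains a neighborhood of $D$ and satisfies $I(E')\leq I(E)+\delta$.

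Mollify $\IND_{E'}$ and interpolate the result linearly on a fine regular triangulation. By Jensen's inequality, this gives a piecewise affine function $u:\bbR^d\to[0,1]$ with compact support in $O$, equal to one near $D$, and with $\int\tau(\nabla u)\,\De x\leq I(E)+2\delta$. By the coarea formula, for some $s\in(0,1)$ the set $P=\{u\geq s\}$ is polyhedral and $I(P)\leq I(E)+2\delta$.

For large $N$, the set $U$ in the definition of $\cL_N(P)$ is finite, contains $ND\cap\bbZ^d$, and lies in $NO$. Its boundary edges are closed at level $h_N$, hence also at level $h$. So $\cL_N(P)\subseteq\mathrm{Dis}_N(D,O)$, and Lemma~\ref{lem:lower} completes the proof.
\end{proof}

\begin{remark}
For $\alpha\leq d-1$, the constants found in~\cite{CMN} depend on the field only through the asymptotics of its covariance and its critical levels. It would be interesting to understand how that behavior emerges from Theorem~\ref{thm:disc} as $\alpha\downarrow d-1$. For the fractional field, the formula proposed in~\cite{CMN} at $\alpha=d-1$ suggests that $\tau$ tends to zero and that the Wulff crystal becomes round.
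\end{remark}

\appendix

\section{Existence of profiles}\label{sec:app}

\begin{proof}[Proof of Lemma~\ref{lem:profile}]
The sets $G_N=[U_N]_N$ have perimeter $N^{1-d}|\pe U_N|\leq C$, hence bounded volume. Pass to a subsequence along which $|G_N|\to V$. Enumerate $\bbZ^d$ as $y_{N,1},y_{N,2},\dots$ so that the volumes $v_{N,k}=|G_N\cap(y_{N,k}+(0,1)^d)|$ are non-increasing in $k$. Then $v_{N,k}\leq C/k$. When $v_{N,k}\leq\frac12$, the relative isoperimetric inequality bounds $v_{N,k}^{(d-1)/d}$ by a constant times the perimeter of $G_N$ in the corresponding open cube. Therefore, for large $K$ and all $N$,
\begin{equation}\label{eq:tail}
\sum_{k>K}v_{N,k}\leq CK^{-1/d}.
\end{equation}

By a diagonal argument, we may assume that each difference $y_{N,k}-y_{N,k'}$ is eventually constant or diverges. Call $k$ and $k'$ equivalent in the first case. Choose one index $k_j$ in each class, and put $z_N^j=y_{N,k_j}$. By the compactness theorem for sets of finite perimeter and another diagonal argument, $G_N-z_N^j$ converges in $L^1_{\mathrm{loc}}$ to a set $F_j$ of finite perimeter, for every $j$.

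Since the sequences $z_N^j$ move apart, $\sum_j|F_j|\leq V$. Each of the first $K$ cubes eventually has a fixed position relative to one of these sequences, so~\eqref{eq:tail} gives $\sum_j|F_j|\geq V-CK^{-1/d}$. Letting $K\to\infty$ proves~\eqref{eq:profile}.
\end{proof}

\end{document}
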